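\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\SB}{{\rm SB}}
\newcommand{\RF}{{\rm RF}}
\newcommand{\et}{e_{\rm t}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

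\begin{document}
\title{Derivation of slender body elastohydrodynamics\\ from three-dimensional fluid--structure interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Models of flagella and flexible fibers replace a thin elastic body in a viscous fluid by an inextensible curve with free ends that moves according to slender body theory. Existing error estimates for this reduction take a one-dimensional description of the fiber as given. Here we start from a three-dimensional, incompressible, nonlinearly viscoelastic solid of radius $\ep$, coupled to Stokes flow by no slip and balance of stress. The fiber may undergo large deflections, and in planar motion it may be driven by an internal active stress. We prove that, for small $\ep$, this free boundary problem has a unique classical solution on any compact time interval on which the limiting curve is free of self-contact. On such an interval the body follows nonlocal slender body theory, regularized at the length $\ep^\gamma$ with $0<\gamma<1/2$, up to an error $O(\ep^{\gamma/2})$. It follows resistive force theory up to an error $O(1/|\log\ep|)$. Inextensibility, the Euler--Bernoulli law, the free end conditions and the drag law are all conclusions of the theorem.
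\end{abstract}

\tableofcontents

\section{Introduction}
A flagellum beating in water is a three-dimensional elastic solid. Its shape is decided by the stresses inside it and by the flow that its own motion creates. The same is true of a cilium, or of a synthetic fiber in a microfluidic channel. At these scales the velocity $u$ and pressure $p$ of the liquid obey the Stokes equations
\[ -\mu\Delta u+\nabla p=0,\qquad \dive u=0, \]
so the basic description of such a filament is a free boundary problem between Stokes flow and nonlinear elasticity.

This problem is rarely solved. Since the work of Machin \cite{machin}, the usual practice has been to make two reductions at once. The solid becomes an inextensible curve that resists bending, and the fluid becomes a linear relation between the force on the curve and its velocity. The relation may be the local resistive force theory of Gray and Hancock \cite{gray}, or the nonlocal slender body theory of Cox \cite{cox}, Lighthill \cite{lighthill}, Keller and Rubinow \cite{keller} and Johnson \cite{johnson}. The resulting equations of \emph{elastohydrodynamics} underlie much of the modeling of swimmers and flexible fibers \cite{wiggins,tornberg}.

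The two reductions have so far been justified separately. On the fluid side, Mori, Ohm and Spirn proved error estimates for slender body theory, first for closed loops \cite{MOS1} and then for fibers with free ends \cite{MOS2}. Their problem is static. A one-dimensional force is prescribed, and the interior of the fiber is replaced by a \emph{fiber integrity condition}, which requires the velocity to be constant on cross sections. Ohm coupled this boundary value problem to a one-dimensional elasticity law and developed a solution theory for closed filaments \cite{ohm1,ohm2}. She also proved convergence to resistive force theory for a related nonlocal curve evolution \cite{ohm3}. H\"ofer, Prange and Sueur \cite{HPS} derived the limiting dynamics of rigid filaments. Elastic filaments with free ends have been analyzed within resistive force theory \cite{MOswim,AO} and in planar Stokes flow \cite{zhou}.

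On the solid side, Mora and M\"uller \cite{MM1,MM2} derived the energy and the equilibria of inextensible rods from three-dimensional elasticity, using the rigidity theorem of \cite{FJM}. Incompressible rods are treated in \cite{EK}, and viscoelastic beams with small deflections in \cite{FM}. These works contain no fluid. For a body of fixed size in a fluid, weak solutions with large deformations are constructed in \cite{BKS}, with a second gradient term in the elastic energy.

In this paper we carry out both reductions together, for the time-dependent problem, with free ends and with a rate. We assume neither fiber integrity nor a rod law, and we add no higher gradient term. To our knowledge, this is the first derivation of filament elastohydrodynamics, local or nonlocal, from a three-dimensional elastic body in a fluid.

\subsection{Fiber geometry}
We write material points as $x=(s,x_\perp)$, and identify $x_\perp=(x_2,x_3)$ with $(0,x_2,x_3)$. The undeformed fiber is a circular cylinder with two caps:
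\[ \Sigma_\ep=\big\{x:\ |s|<1+\ep,\ \ |x_\perp|<\ep\, a\big((|s|-1)/\ep\big)\big\}. \]
Here $a:(-\infty,1]\to[0,1]$ is a fixed continuous concave function, equal to $1$ on $(-\infty,0]$ and to $0$ at $1$, for which $\p\Sigma_\ep$ is smooth. In particular $\Sigma_\ep$ is convex.

Fix $\alpha\in(0,1)$. For a deformation $y\in C^{1,\alpha}(\overline{\Sigma_\ep};\R^3)$ we define
\[ F=\nabla y,\qquad \Xi=F^{\rm T}F-I,\qquad D=y(\Sigma_\ep),\qquad \sep(y)=\inf_{x\ne\wt x}\frac{|y(x)-y(\wt x)|}{|x-\wt x|}. \]
Thus $\Xi$ is the strain, $D$ is the region occupied by the fiber, and $\sep(y)>0$ excludes self-contact. We use the same notation $\sep(Y)$ for curves $Y:[-1,1]\to\R^3$.

\begin{definition}\label{def:adm}
A deformation $y$ is \emph{$C_0$-admissible} if
\[ \det F=1,\qquad \norm{\Xi}_{L^2(\Sigma_\ep)}\le C_0\ep^2,\qquad \norm{\Xi}_{L^\infty}+\ep^\alpha[\Xi]_{C^\alpha}\le C_0\ep^{1/2}. \]
\end{definition}

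The $L^2$ bound is the size of the strain in a rod with curvature of order one. It also leaves room for twist, shear and stretching.

Every smooth unit speed curve $Y$ is the centerline of an admissible deformation. To see this, extend $Y$ slightly past its ends and take a Bishop frame $(Y',n_1,n_2)$, with $Y''=\kappa_1n_1+\kappa_2n_2$. Set $y=Y+\zeta n_1+x_3n_2$, where $\zeta$ is the small root of $(1-\kappa_2x_3)\zeta-\kappa_1\zeta^2/2=x_2$. Then $\det F=1$, $\Xi=O(\ep)$ and $\nabla\Xi=O(1)$.

\subsection{Slender body theory and the reduced models}
We choose units in which the bending stiffness is $1$ and the viscosity of the fluid is
\[ \Lambda=|\log\ep|. \]
The Stokeslet is $\sS(\xi)=I/|\xi|+\xi\otimes\xi/|\xi|^3$. Fix $\gamma\in(0,1/2)$ and let $\delta=\ep^\gamma$. For a curve $Y$ and a force density $f$, define
\begin{align}
8\pi\Lambda\, M^\SB(Y)f(s)&=\Big[4I+\Big(2\log\frac{2\delta}{\ep}-3\Big)\sS(Y'(s))\Big]f(s)+\int_{|r|\le1,\ |s-r|>\delta}\sS\big(Y(s)-Y(r)\big)f(r)\,dr,\label{MSB}\\
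4\pi\, M^\RF(Y)f(s)&=\sS(Y'(s))f(s).\label{MRF}
\end{align}
When $|Y'|=1$ we have $\sS(Y')=I+Y'\otimes Y'$, and \eqref{MRF} is resistive force theory. Formula \eqref{MSB} is nonlocal slender body theory, written with a cutoff as in \cite{cox,lighthill}. Sending $\delta\to0$ for smooth $f$ gives the Keller--Rubinow centerline formula for a cylinder. That limit is not a positive operator, so some regularization is needed in any dynamic model \cite{gotz,tornberg,MOinv}.

Let $\kappa_0(s,t)$ be a smooth function, the \emph{preferred curvature}, and put $n_Y=e_3\times Y'$. We treat two cases together.
\begin{itemize}
\item In the \emph{passive case}, $\kappa_0\equiv0$ and the motion is fully three-dimensional.
\item In the \emph{active case}, $\kappa_0$ is arbitrary, and all curves and all test fields on $[-1,1]$ take values in the plane $e_3^\perp$.
\end{itemize}
With $M=M^\SB$ or $M=M^\RF$, the reduced model is
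\begin{equation}\label{model}
\begin{gathered}
Y_t=M(Y)f,\qquad f=-(Y''-\kappa_0n_Y)''+(\mathsf{T}Y')',\qquad |Y'|=1,\\
Y''-\kappa_0n_Y=0,\qquad (Y''-\kappa_0n_Y)'-\mathsf{T}Y'=0\qquad\text{at }s=\pm1,
\end{gathered}
\end{equation}
where the tension $\mathsf T$ is unknown. Write $\ip{\cdot}{\cdot}$ and $\norm{\cdot}$ for the inner product and norm of $L^2(-1,1)$, and set
\[ \sR(Y)=M(Y)^{-1},\qquad \mc B(Y,t)[V]=\int_{-1}^1\big(Y''\cdot V''-\kappa_0\,(n_Y\cdot V')'\big)\,ds. \]
A \emph{solution} of \eqref{model} is a family of embedded unit speed curves $Y\in H^1(0,T;H^2)$, with $M(Y)$ positive definite, such that for almost every $t$
\begin{equation}\label{modelweak}
\ip{\sR(Y)Y_t}{V}+\mc B(Y,t)[V]=0\qquad\text{for all }V\in H^2\text{ with }V'\cdot Y'=0.
\end{equation}
We fix a smooth embedded unit speed initial curve $Y^0$ that is compatible with the free end conditions. This means that $(Y^0)''-\kappa_0(\cdot,0)n_{Y^0}$ and its first derivative vanish at $s=\pm1$.

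\subsection{The three-dimensional problem}
The fiber is an incompressible Kelvin--Voigt solid. Its stored energy density is
\begin{equation}\label{energy}
G\Big(\frac12(|F|^2-3)+W(\Xi)+\frac32\kappa_0x_2\,\Xi_{11}\Big),\qquad G=\frac{4}{3\pi\ep^4},
\end{equation}
where $W$ is smooth and isotropic, and $W(\Xi)=O(|\Xi|^3)$. The choice $W=0$ is the neo-Hookean solid. At small strain, the first two terms describe any smooth isotropic incompressible material with shear modulus $G$. The last term is an axial stress that contracts one side of the fiber and extends the other. The elastic Cauchy stress $\tau$ in $D$ is given by
\begin{equation}\label{tau}
\tau\circ y=G\Big(F\big(I+2\nabla W(\Xi)+3\kappa_0x_2\,e_1\otimes e_1\big)F^{\rm T}-I\Big).
\end{equation}
The viscosity is $\mu=\Lambda$ in the fluid and $\mu=\lambda\Lambda$ in $D$, for an arbitrary fixed ratio $\lambda>0$. With $\E(u)=\frac12(\nabla u+\nabla u^{\rm T})$, the problem is
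\begin{equation}\label{FSI}
\dive\big(2\mu\E(u)-pI+1_D\tau\big)=0,\quad \dive u=0\quad\text{in }\R^3,\qquad y_t=u\circ y\quad\text{in }\Sigma_\ep.
\end{equation}
The velocity belongs to $\mc V=\{u\in L^6(\R^3):\nabla u\in L^2,\ \dive u=0\}$, and the first equation means
\begin{equation}\label{FSIweak}
\int_{\R^3}2\mu\,\E(u):\E(\phi)+\int_D\tau:\E(\phi)=0\qquad\text{for all }\phi\in\mc V.
\end{equation}
This encodes no slip and continuity of traction on $\p D$. A \emph{classical solution} is a family of embeddings $y\in C^1([0,T];C^{1,\alpha}(\overline{\Sigma_\ep}))$ satisfying \eqref{FSI}.

We take a $C_0$-admissible initial deformation $y^0$ with
\begin{equation}\label{data}
|y^0(s,x_\perp)-Y^0(s)|\le C_0\ep^{1/4}\qquad\text{for }|s|\le1.
\end{equation}
In the active case we also require that $y^0$ commute with the reflection $x_3\mapsto-x_3$, and that $\p_3y^0_3>0$ on $\{x_3=0\}$. The example following Definition \ref{def:adm} satisfies these conditions, with $n_2=e_3$ in the active case.

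\begin{theorem}[Well-posedness]\label{thm:wp}
The model \eqref{model} with $M=M^\RF$ and initial curve $Y^0$ has a unique solution $Y^\RF$ on a maximal interval $[0,T_{\max})$. If $T_{\max}<\infty$, then $\inf_t\sep(Y^\RF(t))=0$.

Fix $T<T_{\max}$. There are $\ep_0>0$ and $C$, depending only on $T,Y^0,\kappa_0,C_0,a,W,\lambda,\alpha,\gamma$, such that the following hold for $\ep\le\ep_0$.
\begin{enumerate}
\item The model \eqref{model} with $M=M^\SB$ and initial curve $Y^0$ has a unique solution $Y^\SB$ on $[0,T]$.
\item Problem \eqref{FSI} has a unique classical solution on $[0,T]$ with $y(0)=y^0$. It is $C$-admissible at all times, and
\[ \sep(y(t))\ge 1/C,\qquad \Lambda\int_0^T\norm{\nabla u}_{L^2(\R^3)}^2\,dt\le C. \]
\end{enumerate}
\end{theorem}

The elastic relaxation time of the material is $\Lambda/G\sim\ep^4|\log\ep|$. Theorem \ref{thm:wp} is therefore a long time statement for \eqref{FSI}, during which the fiber moves by many times its radius. Our main result identifies this motion.

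\begin{theorem}[Error estimate]\label{thm:err}
In the setting of Theorem \ref{thm:wp},
\begin{align}
\sup_{t\le T}\ \sup_{|x_\perp|<\ep}\ \norm{y(\cdot,x_\perp,t)-Y^\SB(\cdot,t)}&\le C\ep^{\gamma/2},\label{errSB}\\
\sup_{t\le T}\ \sup_{|x_\perp|<\ep}\ \norm{y(\cdot,x_\perp,t)-Y^\RF(\cdot,t)}&\le C|\log\ep|^{-1}.\label{errRF}
\end{align}
The averaged centerline $X$ of $y$, defined in \eqref{Xdef}, satisfies the same two bounds in $L^2(0,T;H^2)$. Moreover, let $f^\SB=\sR^\SB(Y^\SB)Y^\SB_t$ and
\[ u^\SB(\xi,t)=\frac1{8\pi\Lambda}\int_{-1}^1\sS\big(\xi-Y^\SB(s,t)\big)f^\SB(s,t)\,ds. \]
Then for every $\zeta\in C_c^\infty(\R^3\times[0,T];\R^3)$,
\begin{equation}\label{errflow}
\Lambda\Big|\int_0^T\!\!\int_{\R^3}(u-u^\SB)\cdot\zeta\Big|\le C_\zeta\,\ep^{\gamma/2}.
\end{equation}
\end{theorem}

In particular, the center of mass of the body follows that of the curve. Any stroke that produces a net displacement in the resistive force model without self-contact therefore also moves a sufficiently thin three-dimensional swimmer. Such strokes are studied in \cite{MOswim}.

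The proof has two main ideas. The first concerns regularity. At the scale of the radius, the strain obeys to leading order an evolution equation of order zero, which does not smooth. We show that on compatible strains its generator satisfies a quadratic identity up to smoothing terms, with roots $-1/\lambda$ and $-1/(1+\lambda)$. Small scales are therefore damped, and the energy controls a H\"older norm of the strain, uniformly in the aspect ratio. This is done in Section \ref{sec:wp}.

The second idea reverses the comparison made in \cite{MOS1,MOS2}. There the slender body approximation is inserted into the three-dimensional problem. We insert the centerline of the three-dimensional solution into the reduced model. Its residual is computed in Section \ref{sec:res} with one test field, which is a Saint-Venant bending field in the solid and is close to a slender body flow in the fluid. This is in the spirit of the method of oscillating test functions \cite{CM}. It requires no expansion of the true solution, and no analysis of its boundary layers at the ends or at $t=0$. Section \ref{sec:err} converts the residual into an error estimate.

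\begin{remark}[Scope]
We do not claim that the exponent in \eqref{errSB} is sharp. The proof uses $\lambda>0$ and the absence of inertia, and it stops before self-contact. The circular cross section and the free ends allow twist to be eliminated. Nonplanar active motion would require a reduced model that keeps track of the material frame, and is not treated here.
\end{remark}

Throughout, $\ep$ is small, and constants $C$ are independent of $\ep$.

\section{Well-posedness of the three-dimensional problem}\label{sec:wp}
In this section we show that the solution of \eqref{FSI} exists and stays admissible as long as the fiber does not approach itself. Self-approach is ruled out in Section \ref{sec:err}.

\subsection{Key inequalities and $\ep$-dependence}\label{sec:key}
We state four lemmas, which are proved in Appendix \ref{app}.

In the first three, both $x$ and $y$ are measured in units of $\ep$. The fiber is then $\Sigma=\ep^{-1}\Sigma_\ep$, of radius $1$. We write $\norm{\cdot}_\alpha$, $\norm{\cdot}_2$ and $\norm{\cdot}_\infty$ for the $C^\alpha$, $L^2$ and $L^\infty$ norms on $\Sigma$, and put $N=\norm{\Xi}_\alpha$. For every $\eta>0$,
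\begin{equation}\label{interp}
\norm{\sigma}_\infty\le\eta\norm{\sigma}_\alpha+C_\eta\norm{\sigma}_2.
\end{equation}

A \emph{cell} is an axial translate of the fixed smooth convex domain $\Sigma_*=10\Sigma_{1/10}$ that is contained in $\Sigma$. We identify each cell with $\Sigma_*$. For each $s_0$, some cell contains $\Sigma\cap\{|s-s_0|\le3\}$. We attach to it a translate $\chi(s)$ of a fixed smooth cutoff, equal to $1$ for $|s-s_0|\le1$ and to $0$ for $|s-s_0|\ge2$. Then $\norm{\sigma}_\alpha\le C\sup_{s_0}\norm{\chi\sigma}_{C^\alpha(\Sigma_*)}$.

\begin{lemma}[Rigidity]\label{lem:rigid}
There is $N_0>0$ with the following property. If $\det F=1$ and $N\le N_0$, then for each cell one can compose $y$ with a rigid motion so that $d=y-{\rm id}$ satisfies
\[ \norm{d}_{C^{1,\alpha}(\Sigma_*)}\le CN,\qquad \norm{d}_{H^1(\Sigma_*)}\le C\norm{\Xi}_{L^2(\Sigma_*)}. \]
\end{lemma}

We then say that $y$ is \emph{normalized} on the cell.

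Let $\mc P$ be the orthogonal projection of the symmetric matrix fields in $L^2(\R^3)$ onto $\E(\mc V)$. Given an embedding $y$ and a symmetric field $\sigma$ on $\Sigma$, let $v\in\mc V$ satisfy $\E(v)=\mc P(1_D\,\sigma\circ y^{-1})$, and define
\[ \mc G_y\sigma=(\nabla v)\circ y,\qquad P_y\sigma=\E(v)\circ y. \]
These operators are covariant under rigid motions of $y$. If $\det F=1$, then $0\le P_y\le1$ on $L^2$. We write $\mc G_*$ and $P_*$ for the corresponding operators for the identity map of $\Sigma_*$.

\begin{lemma}[Localization]\label{lem:local}
The operator $\sigma\mapsto v\circ y$ is bounded from $C^\alpha(\overline\Sigma)$ to $C^{1,\alpha}(\overline\Sigma)$. It depends smoothly on the embedding $y\in C^{1,\alpha}$, as do $\mc G_y$ and $P_y$. Suppose that $\det F=1$, $N\le N_0$, $\sep(y)\ge c_0$, and $y$ is normalized on a cell. Then
\begin{equation}\label{localize}
\norm{\chi\,\mc G_y\sigma-\mc G_*(\chi\sigma)}_{C^\alpha(\Sigma_*)}\le C\big(N\norm{\sigma}_\alpha+\norm{\sigma}_\infty+\norm{\sigma}_2\big),
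\end{equation}
where $C$ depends on $c_0$. The same bound holds for $P_y$ and $P_*$.
\end{lemma}

\begin{lemma}[Quadratic identity]\label{lem:quad}
If $d\in C^{1,\alpha}(\overline{\Sigma_*})$ and $\dive d=0$, then
\begin{equation}\label{quad}
\norm{(P_*-1)(2P_*-1)\E(d)}_{C^\alpha(\Sigma_*)}\le C\norm{d}_{C^\alpha(\Sigma_*)}.
\end{equation}
For every $\lambda>0$, the operator $A_*=1+(\lambda-1)P_*$ is invertible on $C^\alpha(\overline{\Sigma_*})$.
\end{lemma}

The last lemma is stated in the original units. It is a divergence-free counterpart of the extension lemma of \cite{MOS2}.

\begin{lemma}[Extension]\label{lem:ext}
Let $y$ be $C_1$-admissible with $\sep(y)\ge c_0$. Every divergence-free $w\in H^1(D)$ has an extension $\wt w\in\mc V$ with
\[ \norm{\nabla\wt w}_{L^2(\R^3)}\le C\big(\ep^{-1}\norm{w}_{L^2(D)}+\norm{\nabla w}_{L^2(D)}\big). \]
\end{lemma}

\subsection{Existence, uniqueness, and strain estimate}

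\begin{proposition}\label{prop:3d}
Fix $T,C_0,c_0>0$. There is $C_1$ such that the following holds for small $\ep$. If $y^0$ is $C_0$-admissible and $\sep(y^0)>c_0$, then \eqref{FSI} has a unique classical solution on an interval $[0,T']$ with $0<T'\le T$, and either $T'=T$ or $\sep(y(T'))=c_0$. On this interval $y$ is $C_1$-admissible, $\sep(y)\ge c_0$, and
\[ \Lambda\int_0^{T'}\norm{\nabla u}_{L^2}^2\,dt\le C_1. \]
\end{proposition}

\begin{proof}
In Steps 1 and 3 we measure length in units of $\ep$, stress in units of $G$, and time in units of $\Lambda/G$. The viscosities become $1$ and $\lambda$. We regard $\tau$ as a function on $\Sigma$.

\emph{Step 1: Local existence.} Equation \eqref{FSIweak} has a unique solution $u\in\mc V$, by the Lax--Milgram theorem. In terms of $\Theta=2\E(u)\circ y$, it gives
\begin{equation}\label{Theta}
A_y\Theta=-P_y\tau,\qquad A_y=1+(\lambda-1)P_y,
\end{equation}
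and $-2u$ is the field $v$ associated with $\sigma=\tau+(\lambda-1)\Theta$.

Suppose that $\det F=1$, $\sep(y)\ge c_0$ and $N\le N_0$. Then $A_y\ge\min(1,\lambda)$ on $L^2$. On each cell we use \eqref{localize} and invert $A_*$. Taking the supremum over cells gives
\[ \norm{\sigma}_\alpha\le C\big(\norm{A_y\sigma}_\alpha+N\norm{\sigma}_\alpha+\norm{\sigma}_\infty+\norm{\sigma}_2\big). \]
After decreasing $N_0$ and using \eqref{interp}, we obtain
\begin{equation}\label{Ainv}
\norm{\sigma}_\alpha\le C\big(\norm{A_y\sigma}_\alpha+\norm{A_y\sigma}_2\big).
\end{equation}
The bound is uniform when $\lambda$ is replaced by any number between $1$ and $\lambda$. By the method of continuity, $A_y$ is invertible on $C^\alpha$. It remains invertible for all nearby embeddings.

By Lemma \ref{lem:local}, $y_t=u\circ y$ is thus an ordinary differential equation in $C^{1,\alpha}$, with a smooth vector field near each such $y$. This gives local existence and uniqueness. The constraint $\det F=1$ is preserved, since $F_t=((\nabla u)\circ y)F$ and $\dive u=0$. Let $[0,T')$, with $T'\le T$, be the largest interval on which the solution exists with $N<N_0$ and $\sep(y)>c_0$.

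\emph{Step 2: Energy estimate.} Here we use the original units. Let $\mc H(t)$ be the integral of \eqref{energy} over $\Sigma_\ep$. Taking $\phi=u$ in \eqref{FSIweak} gives
\[ \frac{d\mc H}{dt}+\int_{\R^3}2\mu|\E(u)|^2=\frac{3G}2\int_{\Sigma_\ep}\p_t\kappa_0\,x_2\,\Xi_{11}\le C\ep^{-2}\norm{\Xi}_{L^2}. \]
Since $\tr\log(I+\Xi)=0$, we have $|F|^2-3=\frac12|\Xi|^2+O(|\Xi|^3)$. For small $N_0$ and a suitable $C$, it follows that $\mc H+C$ is comparable to $1+\ep^{-4}\norm{\Xi}_{L^2}^2$. Also $\int2|\E(u)|^2=\int|\nabla u|^2$. Gronwall's inequality yields
\begin{equation}\label{energybd}
\sup_{t<T'}\norm{\Xi}_{L^2(\Sigma_\ep)}\le C\ep^2,\qquad \Lambda\int_0^{T'}\norm{\nabla u}_{L^2}^2\,dt\le C.
\end{equation}

\emph{Step 3: H\"older bound for the strain.} In rescaled units, \eqref{energybd} reads $\norm{\Xi}_2\le C\ep^{1/2}$. The active part of the stress is $O(\ep)$ in $C^\alpha$ and $O(\ep^{1/2})$ in $L^2$. By \eqref{localize}, \eqref{Theta} and \eqref{Ainv},
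\begin{equation}\label{Thetabd}
\norm{\tau}_2+\norm{\Theta}_2\le C\ep^{1/2},\qquad \norm{\tau}_\alpha+\norm{\Theta}_\alpha\le C(N+\ep^{1/2}).
\end{equation}
Let $\eta\in(0,1)$, and set $\varrho=N^2+\eta N+C_\eta\ep^{1/2}$ with $C_\eta$ sufficiently large. In this step $O(\varrho)$ refers to the norm of $C^\alpha(\Sigma_*)$, with a constant independent of $\eta$.

Fix a cell and a time, and normalize $y$ on the cell. This changes neither $\Xi$ nor $\Xi_t=F^{\rm T}\Theta F$. Lemma \ref{lem:rigid} gives $\tau=\Xi+O(\varrho)$ and $\Xi_t=\Theta+O(\varrho)$. Multiply \eqref{Theta} by $\chi$, and use \eqref{interp}, \eqref{localize} and \eqref{Thetabd}. For $w=\chi\Xi$ we find
\begin{equation}\label{weq}
w_t=-\mc Tw+O(\varrho),\qquad \mc T=A_*^{-1}P_*.
\end{equation}

We next use that $w$ is almost a compatible strain. We have $\Xi=2\E(d)+\nabla d^{\rm T}\nabla d$. Since $\det(I+\nabla d)=1$, we also have $\dive d=O(N^2)$ in $C^\alpha$. Interpolation between the two bounds of Lemma \ref{lem:rigid} gives $d=O(\varrho)$. Hence $\dive(\chi d)=O(\varrho)$. Extend this divergence to a compactly supported $C^\alpha$ function, and subtract the gradient of its Newtonian potential from $\chi d$. The result is a divergence-free $d_1\in C^{1,\alpha}$ with
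\[ w=2\E(d_1)+O(\varrho),\qquad d_1=O(\varrho). \]
Lemma \ref{lem:quad} now gives
\[ \Big(\mc T-\frac1\lambda\Big)\Big(\mc T-\frac1{1+\lambda}\Big)w=\frac{A_*^{-2}(P_*-1)(2P_*-1)w}{\lambda(1+\lambda)}=O(\varrho). \]
Set $w_1=(\mc T-\frac1{1+\lambda})w$. The operator $\mc T$ does not depend on time, so \eqref{weq} becomes the damped triangular system
\[ \p_tw_1=-\frac{w_1}\lambda+O(\varrho),\qquad \p_tw=-\frac{w}{1+\lambda}-w_1+O(\varrho). \]
Integrate these equations in turn, and take the supremum over cells. For $\overline N=\sup_{t<T'}N$ we get
\[ \overline N\le C\big(N(0)+\overline N^2+\eta\overline N+C_\eta\ep^{1/2}\big). \]
Because of the damping, no factor of the length of the rescaled time interval appears. Choosing $\eta$ and $N_0$ small gives $\overline N\le C\ep^{1/2}$.

\emph{Step 4: Continuation.} By \eqref{localize} and \eqref{Thetabd}, $F_t$ is bounded in $C^\alpha$ and $u$ is bounded in $L^6$ on $[0,T')$. Hence $y(t)$ converges in $C^{1,\alpha}$ as $t\to T'$. The limit has $N\le C\ep^{1/2}<N_0$ and $\sep\ge c_0$, so Step 1 applies to it. By maximality, $T'=T$ or $\sep(y(T'))=c_0$.
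\end{proof}

In the active case, uniqueness shows that $y(t)$ commutes with the reflection. On $\{x_3=0\}$ the vector $\p_3y$ is then a multiple of $e_3$. The multiple stays positive because $\det F=1$.

\section{Slender body residuals}\label{sec:res}
We now show that the centerline of the solution of \eqref{FSI} nearly satisfies \eqref{modelweak}. We work at a fixed time, with a $C_1$-admissible deformation $y$.

\subsection{Centerline and integral estimates}
Let $\Sigma_\ep^0=\Sigma_\ep\cap\{|s|\le1\}$. For a function $g$ on this cylinder, let $\overline g(s)$ be its mean over the cross section at $s$, and let $g^\circ(s)$ be its mean over the boundary circle. Put $z=y-\overline y$.

We average along the fiber at the scale
\[ h=\ep^{3/4},\qquad \ep\ll h\ll\delta. \]
Let $\rho\in C_c^\infty(-1,1)$ be an even probability density and $\rho_h=h^{-1}\rho(\cdot/h)$. For $|s|\le1$ define
\begin{equation}\label{Xdef}
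Jg(s)=\int\rho_h\big((1-h)s-r\big)g(r)\,dr,\qquad X=Jy^\circ.
\end{equation}
Only points with $|r|<1$ and $|r-s|\le2h$ enter the integral. We have $(Jg)'=(1-h)Jg'$. The adjoint $J^*$ maps $L^2(-1,1)$ into $C_c^\infty(-1,1)$.

\begin{lemma}\label{lem:geom}
There is a piecewise constant $Q:(-1-\ep,1+\ep)\to SO(3)$ such that
\begin{equation}\label{FQ}
|F(s,x_\perp)-Q(r)|\le C(\ep+|s-r|)^{1/2},\qquad \norm{F-Q}_{L^2(\Sigma_\ep)}+\norm{\p_sz}_{L^2(\Sigma_\ep^0)}\le C\ep^2.
\end{equation}
For $s,r\in[-1,1]$ with $|s-r|\le2h$,
\begin{equation}\label{close}
|y(s,x_\perp)-X(s)|\le Ch,\qquad |X'(s)-Q(r)e_1|\le Ch^{1/2},\qquad |z(r,x_\perp)-Q(s)x_\perp|\le C\ep h^{1/2}.
\end{equation}
With $\varsigma=|X'|^2-1$,
\begin{gather}
\norm{X''}\le C,\qquad \norm{\varsigma}_{L^\infty}+\norm{\varsigma'}^2\le C\ep^{1/2},\label{inext}\\
\norm{X'\cdot J\p_sz+X''\cdot Qx_\perp}_{L^2(\Sigma_\ep^0)}\le C\ep^{9/4}.\label{EB}
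\end{gather}
\end{lemma}

Estimate \eqref{inext} is approximate inextensibility. Estimate \eqref{EB} is the Euler--Bernoulli relation between axial strain and curvature.

\begin{proof}
As in \cite{MM1}, cut the fiber into slabs of length between $\ep/2$ and $\ep$. On the $j$th slab, let $Q=Q_j$ be the rotation given by Lemma \ref{lem:rigid} for a cell that contains this slab and its neighbors. These cells have bounded overlap, so
\[ |F-Q|\le C\ep^{1/2},\qquad \norm{F-Q}_{L^2}\le C\ep^2,\qquad \sum_j|Q_{j+1}-Q_j|^2\le C\ep^{-3}\norm{\Xi}_{L^2}^2\le C\ep. \]
The Cauchy--Schwarz inequality and $\p_sz=Fe_1-\overline{Fe_1}$ give \eqref{FQ}. They also give
\begin{equation}\label{modulus}
\norm{\overline y'-Qe_1}\le C\ep,\qquad \norm{\overline y'(\cdot+\eta)-\overline y'}\le C(\ep+|\eta|),
\end{equation}
where the last norm is taken over the set on which both terms are defined.

The function $z-Qx_\perp$ has mean zero on each cross section. The trace and Poincar\'e inequalities on the disc therefore give $\norm{y^\circ-\overline y}\le C\ep^2$. Thus $\overline X=J\overline y$ satisfies
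\[ \norm{X-\overline X}_{H^2}\le C\ep^2/h^2=C\ep^{1/2}, \]
and it suffices to prove the remaining bounds for $\overline X$. Now \eqref{close} follows from \eqref{FQ}. The bound on $\overline X''$ follows from \eqref{modulus}, since $\int\rho_h'=0$.

For the other estimates we use a commutator identity of the type in \cite{CET}:
\[ J\overline y'\cdot Jg-J(\overline y'\cdot g)=-\frac12\iint\rho_h\big((1-h)s-r\big)\rho_h\big((1-h)s-\wt r\big)\big(\overline y'(r)-\overline y'(\wt r)\big)\cdot\big(g(r)-g(\wt r)\big)\,dr\,d\wt r. \]
The increment of $\overline y'$ here is $O(h^{1/2})$. Differentiating in $s$, we obtain for any constant $k$
\begin{equation}\label{comm}
\norm{(J\overline y'\cdot Jg)'}\le Ch^{-1}\norm{\overline y'\cdot g-k}+Ch^{-1/2}\sup_{|\eta|\le2h}\norm{g(\cdot+\eta)-g}.
\end{equation}

First take $g=\overline y'$ and $k=1$. Since $|\overline y'|^2=1+O(\ep^{1/2})$, the identity gives $|\overline X'|^2=1+O(\ep^{1/2})$. By \eqref{modulus}, the right side of \eqref{comm} is at most $C(\ep/h+h^{1/2})\le C\ep^{1/4}$. This proves \eqref{inext}.

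Next take $g=z(\cdot,x_\perp)$ and $k=0$. The function $\overline y'\cdot z$ has mean zero on cross sections. Its transverse derivatives $\overline y'\cdot Fe_i$, $i=2,3$, are $O(\ep^2)$ in $L^2(\Sigma^0_\ep)$. Hence $\norm{\overline y'\cdot z}_{L^2(\Sigma^0_\ep)}\le C\ep^3$. Squaring \eqref{comm} and integrating in $x_\perp$ gives
\[ \norm{\p_s(\overline X'\cdot Jz)}_{L^2(\Sigma_\ep^0)}\le C(\ep^3/h+h^{1/2}\ep^2)\le C\ep^{9/4}. \]
Expand the derivative and use $Jz=Qx_\perp+O(\ep h^{1/2})$. This proves \eqref{EB}.
\end{proof}

Let $\mc K$ denote a class of curves of the form
\[ \mc K=\{Y\in H^2(-1,1):\ \norm{Y'}_{H^1}\le C_2,\ \sep(Y)\ge c_2\}. \]
If $\sep(y)\ge c_0$, then $X$ lies in such a class, with constants independent of $\ep$. Indeed, \eqref{inext} bounds short chords of $X$ from below, and \eqref{close} bounds long ones.

\begin{lemma}\label{lem:M}
Fix $\mc K$. For small $\ep$, all $Y,\wt Y\in\mc K$ and all $V\in H^1(-1,1)$, the following hold.
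\begin{enumerate}
\item For both models, $\sR(Y)$ is self-adjoint on $L^2$, and
\[ C^{-1}\le\sR(Y)\le C,\qquad \norm{\sR(Y)-\sR(\wt Y)}_{L^2\to L^2}\le C\norm{Y'-\wt Y'}_{L^\infty}. \]
\item The function $g=\sR^\SB(Y)V$, extended by zero to $\R$, satisfies
\[ \norm{g}_{L^\infty}+\sup_{\eta\ne0}|\eta|^{-1/2}\norm{g(\cdot+\eta)-g}_{L^2(\R)}\le C\norm{V}_{H^1}. \]
\item $\norm{\sR^\SB(Y)V-\sR^\RF(Y)V}\le C\Lambda^{-1}\norm{V}_{H^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $S(s)=\sS(Y'(s))$ is uniformly positive definite and bounded in $C^{1/2}$. Part 1 is then clear for $M^\RF$. Write
\begin{equation}\label{split}
8\pi\Lambda M^\SB=S(L+H)+B,\qquad L=2\log(2\delta/\ep).
\end{equation}
Here $H$ is convolution with $1_{\{\delta<|s|<2\}}/|s|$, restricted to $[-1,1]$. This kernel has $L^1$ norm $L_1=2\log(2/\delta)$, so
\begin{equation}\label{gap}
L-L_1=2(1-2\gamma)\Lambda.
\end{equation}
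The operator $B$ is the sum of $4I-3S$ and the integral operator with kernel $1_{\{|s-r|>\delta\}}k(s,r)$, where
\[ k(s,r)=\frac1{|s-r|}\Big[\sS\Big(\frac{Y(s)-Y(r)}{s-r}\Big)-\sS(Y'(s))\Big]. \]
The bracket is uniformly $C^{1/2}$ in $s$ and vanishes at $s=r$. Hence $|k|\le C|s-r|^{-1/2}$, and $|k(s+\eta,r)-k(s,r)|\le C|\eta|^{1/2}/|s-r|$ for $|s-r|>2|\eta|$. The integral of $|k|$ in $r$ over a set of measure $C|\eta|$ is at most $C|\eta|^{1/2}$. It follows that $B$ is bounded on $L^2$ and on $L^\infty$, uniformly in $\ep$, and that
\[ \norm{Bg}_{C^{1/2}}\le C\Lambda\norm{g}_{L^\infty}. \]

Since $S(s)=S(s)^{1/2}S(r)^{1/2}+O(|s-r|^{1/2})$, we have
\[ 8\pi\Lambda\ip{M^\SB g}{g}\ge(L-L_1)\norm{S^{1/2}g}^2-C\norm{g}^2. \]
With \eqref{gap} this gives $C^{-1}\le M^\SB\le C$. Symmetry is visible in \eqref{MSB}. The kernels in \eqref{MSB} for $Y$ and $\wt Y$ differ by at most $C\norm{Y'-\wt Y'}_{L^\infty}/|s-r|$. Schur's test gives the Lipschitz bound for $M^\SB$, and hence for its inverse. This proves part 1.

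For part 2, the equation for $g$ is
\[ (L+H)g=S^{-1}(8\pi\Lambda V-Bg). \]
By \eqref{gap} it is solved by a Neumann series in $L^\infty$, so $\norm{g}_{L^\infty}\le C\norm{V}_{H^1}$. The right side is then at most $C\Lambda\norm{V}_{H^1}$ in $C^{1/2}$. Subtract the equation at $s$ from the equation at $s+\eta$ when both points lie in $[-1,1]$. Use the bound on $\norm{g}_{L^\infty}$ when only one does. This gives
\[ L\norm{g(\cdot+\eta)-g}_{L^2(\R)}\le L_1\norm{g(\cdot+\eta)-g}_{L^2(\R)}+C\Lambda|\eta|^{1/2}\norm{V}_{H^1}, \]
and \eqref{gap} completes part 2.

For part 3, let $\norm{V}_{H^1}=1$ and $g_0=4\pi S^{-1}V$. This function is bounded in $C^{1/2}$, so
\[ Hg_0=2\gamma\Lambda g_0+O(1+|\log(1-s^2)|). \]
By \eqref{split}, $\norm{M^\SB g_0-V}\le C/\Lambda$. Now apply $\sR^\SB$.
\end{proof}

\subsection{Slender body velocity residual}
From now on $\sep(y)\ge c_0$. The next proposition extends a velocity of the body into the fluid so that the viscous work is given by slender body theory. A function $V(s)$ is continued to the caps by its end values.

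\begin{proposition}\label{prop:fluid}
Let $V\in H^1((-1,1);\R^3)$ with $\norm{V}_{H^1}\le C$, and let $\phi_1\in H^1(D)$ be divergence-free, with
\begin{equation}\label{phi1}
\ep^{-1}\norm{\phi_1\circ y-V}_{L^2(\Sigma_\ep)}+\norm{\nabla\phi_1}_{L^2(D)}\le C\ep^{1/4}.
\end{equation}
Then $\phi_1$ has an extension $\phi\in\mc V$ such that, for every $u\in\mc V$ and $U=J(u\circ y)^\circ$,
\begin{equation}\label{fluidres}
\Big|\Lambda\int_{\R^3}\nabla u:\nabla\phi-\ip{\sR^\SB(X)V}{U}\Big|\le C\delta^{1/2}\norm{\nabla u}_{L^2}.
\end{equation}
Moreover, $\norm{U}\le C\Lambda^{1/2}\norm{\nabla u}_{L^2}$.
\end{proposition}

\begin{proof}
Write $\wt x=(r,\ep\cos\theta,\ep\sin\theta)$ and $dm=d\theta\,dr/(2\pi)$. For $g\in L^2$ let $\wt g=J^*g$, extended by zero, and define
\[ v(\xi)=\frac1{8\pi\Lambda}\int\sS\big(\xi-y(\wt x)\big)\wt g(r)\,dm. \]
This is the Stokes flow due to a force on the actual lateral surface of the fiber. Thus $v\in\mc V$, and
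\begin{equation}\label{recip}
\Lambda\int_{\R^3}\nabla u:\nabla v=\ip{\wt g}{(u\circ y)^\circ}=\ip gU.
\end{equation}
For all $x$ we have
\begin{equation}\label{logint}
\int_{|r|\le1}|x-\wt x|^{-1}dm\le C\Lambda.
\end{equation}
Take $u=v$ in \eqref{recip}, and use \eqref{logint}, $\sep(y)\ge c_0$ and Schur's test. This gives $\Lambda\norm{\nabla v}_{L^2}^2\le C\norm g^2$. The bound on $U$ follows from \eqref{recip} by duality.

Now take $g=\sR^\SB(X)V$. The function $\wt g$ is a mollified dilate of $g$. Also $|\wt g(r)-g(r)/(1-h)|$ is bounded by a constant times the mean of $|g(r+\eta)-g(r)|$ over $|\eta|\le3h$. Lemma \ref{lem:M} therefore gives
\begin{equation}\label{gt}
|\wt g|+h|\wt g'|\le C,\qquad \norm{\wt g(\cdot+\eta)-\wt g}_{L^2(\R)}\le C|\eta|^{1/2},\qquad \norm{\wt g-g}\le Ch^{1/2}.
\end{equation}
We will show that $v$ is close to $V$ throughout the body.

\emph{The straight cylinder.} For $0\ne\xi\perp e_1$ with $|\xi|\le2\ep$, direct integration gives
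\[ \int_{-\delta}^\delta\sS(\eta e_1+\xi)\,d\eta=2\log\frac{2\delta}{|\xi|}\,(I+e_1\otimes e_1)-2e_1\otimes e_1+2\frac{\xi\otimes\xi}{|\xi|^2}+O(\ep^2/\delta^2). \]
Put $\xi=x_\perp-\wt x_\perp$ with $|x_\perp|<\ep$, and average in $\theta$. The mean of $\log|\xi|$ is $\log\ep$. In complex notation, $\xi/\overline\xi$ is a function of $e^{i\theta}$ that extends holomorphically to the unit disc and vanishes at the origin. Its mean is zero, so the mean of $\xi\otimes\xi/|\xi|^2$ is $\frac12(I-e_1\otimes e_1)$. Hence
\begin{equation}\label{cyl}
\int_{|r-s|<\delta}\sS(x-\wt x)\,dm=4I+\Big(2\log\frac{2\delta}\ep-3\Big)\sS(e_1)+O(\ep^2/\delta^2).
\end{equation}
The main term does not depend on $x$. Letting the cutoff length tend to infinity, we also obtain
\begin{equation}\label{cylgrad}
\int_{r\in\R}\nabla\sS(x-\wt x)\,dm=0\qquad\text{for }|x_\perp|<\ep.
\end{equation}
To transfer these identities to $D$, let $Q=Q(s)$. By \eqref{FQ}, convexity of $\Sigma_\ep$ and $\sep(y)\ge c_0$,
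\begin{equation}\label{kerdiff}
\big|\nabla^j\sS\big(y(x)-y(\wt x)\big)-\nabla^j\sS\big(Q(x-\wt x)\big)\big|\le C\frac{(\ep+|s-r|)^{1/2}}{|x-\wt x|^{1+j}},\qquad j=0,1,\quad |r|\le1.
\end{equation}

\emph{The value of $v$.} Fix $x_\perp$. We make the following replacements in the integral for $8\pi\Lambda\,v(y(s,x_\perp))$, and measure the errors in $L^2(-1,1)$.
\begin{enumerate}
\item For $|r-s|>\delta$, replace the kernel by $\sS(X(s)-X(r))$. By \eqref{close}, the error is at most $Ch/\delta$.
\item For $|r-s|<\delta$, replace it by $\sS(Q(x-\wt x))$. By \eqref{logint} and \eqref{kerdiff}, the error is at most $C(\ep^{1/2}\Lambda+\delta^{1/2})$.
\item In the latter integral, replace $\wt g(r)$ by $\wt g(s)$. By \eqref{gt} and Minkowski's inequality, the error is at most $C\int_0^\delta\eta^{-1/2}d\eta\le C\delta^{1/2}$. This step includes the layers at the two ends.
\item Apply \eqref{cyl}, replace $Qe_1$ by $X'$, and then replace $\wt g$ by $g$ everywhere. The error is at most $C(\ep^2/\delta^2+\Lambda h^{1/2})$.
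\end{enumerate}
What remains is $8\pi\Lambda M^\SB(X)g=8\pi\Lambda V$. Since $\gamma<1/2$, each error is at most $C\delta^{1/2}$. On the caps, which have volume $O(\ep^3)$, $v$ is bounded by \eqref{logint}. Therefore
\begin{equation}\label{vval}
\ep^{-1}\norm{v\circ y-V}_{L^2(\Sigma_\ep)}\le C\delta^{1/2}/\Lambda.
\end{equation}

\emph{The gradient of $v$.} By \eqref{gt}, \eqref{cylgrad} and \eqref{kerdiff}, for every $x\in\Sigma_\ep$,
\[ \Lambda|\nabla v(y(x))|\le C\int_{r\in\R}\frac{(\ep+|s-r|)^{1/2}+\min(1,|s-r|/h)}{|x-\wt x|^2}\,dm\le C\Lambda\frac\ep h\int_0^{2\pi}\frac{d\theta}{|x_\perp-\wt x_\perp|}. \]
The last integral is at most $C\ep^{-1}\big(1+\log\frac{\ep}{\ep-|x_\perp|}\big)$, which is bounded in $L^2(\Sigma_\ep)$. Hence $\norm{\nabla v}_{L^2(D)}\le C\ep/h=C\ep^{1/4}$.

Finally, apply Lemma \ref{lem:ext} to $w=\phi_1-v$. Since $\Lambda\ep^{1/4}\le C\delta^{1/2}$, the bounds \eqref{phi1} and \eqref{vval} and the gradient bound give $\Lambda\norm{\nabla\wt w}_{L^2}\le C\delta^{1/2}$. Set $\phi=v+\wt w$. Then \eqref{fluidres} follows from \eqref{recip}.
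\end{proof}

\subsection{Slender body force residual}
We next construct the test field inside the body. The stress there is of order $\ep^{-3}$, so the symmetric gradient of this field must be known with an error much smaller than $\ep$.

\begin{proposition}\label{prop:solid}
Let $V\in H^2$ satisfy $V'\cdot X'=0$ and $\norm{V}_{H^2}\le1$. In the active case, assume that $V$ is planar and that $y$ has the symmetry and the sign of $\p_3y_3$ required of $y^0$. There is a divergence-free $\phi_1\in H^1(D)$ that satisfies \eqref{phi1} and
\begin{equation}\label{solidres}
\norm{\E(\phi_1)}_{L^2(D)}\le C\ep^2,\qquad \Big|\int_D\tau:\E(\phi_1)-\mc B(X,t)[V]\Big|\le C\ep^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: An angular velocity without twist.} Let $\hat e=X'/|X'|$, and set
\[ \omega_0=\frac{\hat e\times V'}{|X'|},\qquad \omega(s)=\omega_0(s)+\hat e(s)\int_{-1}^s\hat e'\cdot\omega_0\,dr. \]
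Then $\norm{\omega}_{H^1}\le C$, $V'=\omega\times X'$ and $\omega'\cdot X'=0$. The last property can be arranged because the ends are free to spin. Put $b=X'\times\omega'$. Differentiating $V'=\omega\times X'$ gives
\begin{equation}\label{bV}
X''\cdot V''=-X''\cdot b.
\end{equation}

\emph{Step 2: The test field.} Define
\[ \wt\omega(r)=\omega(-1)+\int_{-1}^rJ^*\omega',\qquad \wt b=J^*b,\qquad \wt V(r)=V(-1)+\int_{-1}^r\wt\omega\times\overline y'. \]
The difference $|\wt\omega(r)-\omega(r)|$ is bounded by the integral of $|\omega'|$ over $|s-r|\le2h$. With \eqref{close}, this gives $|\wt\omega-\omega|+|\wt V-V|\le Ch^{1/2}$. On $\Sigma^0_\ep$ let
\begin{equation}\label{testfield}
\phi_0\circ y=\wt V+\wt\omega\times z+q,\qquad q=-\tfrac12(\wt b\cdot z)z+\tfrac14|z|^2\wt b.
\end{equation}
The term $q$ is the lateral contraction in Saint-Venant's solution for pure bending. Near $s=\pm1$ both $\wt\omega'$ and $\wt b$ vanish, so $\phi_0$ is a rigid velocity field there. We continue it as such to the caps.

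Let $\et=Qe_1$ and $\ell=J^*|\omega'|$, so that $\norm\ell\le C$. By \eqref{FQ} and \eqref{close},
\begin{gather*}
|\et\cdot\wt\omega'|+|\wt b-\et\times\wt\omega'|\le Ch^{1/2}\ell,\qquad |\et\cdot z|\le C\ep h^{1/2},\\
F^{-\rm T}e_1=\et+O(\ep^{1/2}),\qquad (\nabla z)F^{-1}=I-\et\otimes\et+O(\ep^{1/2}).
\end{gather*}
The gradient of $\wt V+\wt\omega\times z$ with respect to $y$ is exactly the skew matrix $\wt\omega\times{}$ plus $(\wt\omega'\times z)\otimes F^{-\rm T}e_1$. The bounds above give
\[ \wt\omega'\times z=(\wt b\cdot z)\et+O(\ep h^{1/2}\ell). \]
The derivative of $q$ in $z$ is $-\frac12(\wt b\cdot z)I+\frac12(\wt b\otimes z-z\otimes\wt b)$. Multiplication by $(\nabla z)F^{-1}$ turns this into $-\frac12(\wt b\cdot z)(I-\et\otimes\et)$, plus a skew matrix, plus $O(\ep h^{1/2}\ell)$. Differentiating $\wt b$ contributes $O(\ep^2|\wt b'|)$, and $\norm{\wt b'}\le C/h$. Altogether,
\begin{equation}\label{SV}
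\Big\lVert\E(\phi_0)\circ y-\tfrac12(\wt b\cdot z)(3\et\otimes\et-I)\Big\rVert_{L^2(\Sigma_\ep)}\le C\ep^2(h^{1/2}+\ep/h)\le C\ep^{9/4},
\end{equation}
where the main term is zero on the caps.

The main term is trace-free. Thus $\norm{\dive\phi_0}_{L^2(D)}\le C\ep^{9/4}$, and we set
\[ \phi_1=\phi_0-\nabla\Delta^{-1}(1_D\dive\phi_0). \]
The correction is $O(\ep^{9/4})$ in $L^6(\R^3)$, and its gradient is $O(\ep^{9/4})$ in $L^2(\R^3)$. Hence $\phi_1$ is divergence-free in $D$ and still satisfies \eqref{SV}. It also satisfies \eqref{phi1} and the first bound in \eqref{solidres}.

\emph{Step 3: The elastic work.} Write $F=Q(I+\Upsilon)$. By \eqref{FQ}, $|\Upsilon|^2$ is $O(\ep^{5/2})$ in $L^2(\Sigma_\ep)$. Incompressibility gives $\tr\Upsilon=O(|\Upsilon|^2)$. From \eqref{tau} we get $\norm{\tau}_{L^2(D)}\le CG\ep^2$ and
\[ G^{-1}(\tau\circ y):\tfrac12(3\et\otimes\et-I)=3\Upsilon_{11}+3\kappa_0x_2+O(\ep^{5/2})\quad\text{in }L^2(\Sigma_\ep). \]
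The shear, the twist and the deformation of the cross section have dropped out. Moreover,
\[ \Upsilon_{11}=(\et\cdot\overline y'-1)+\et\cdot\p_sz. \]
The first term is the mean stretching. It does not depend on $x_\perp$, so it integrates to zero against $\wt b\cdot z$. Therefore
\[ \int_D\tau:\E(\phi_1)=3G\int_{\Sigma^0_\ep}(J^*b\cdot z)(\et\cdot\p_sz+\kappa_0x_2)+O(\ep^{1/4}). \]

Write out $J^*$, so that $b$ is evaluated at $s$ and the other factors at $r$, with $|s-r|\le2h$. Replace the undifferentiated $z(r,x_\perp)$ by $Q(s)x_\perp$, $\et(r)$ by $X'(s)$, and $\kappa_0(r,t)$ by $\kappa_0(s,t)$. By \eqref{FQ} and \eqref{close}, this costs $O(h^{1/2})$. Using \eqref{EB} next, we obtain
\begin{align*}
\int_D\tau:\E(\phi_1)&=3G\int_{\Sigma^0_\ep}(b\cdot Qx_\perp)(X'\cdot J\p_sz+\kappa_0x_2)+O(\ep^{1/4})\\
&=3G\int_{\Sigma^0_\ep}(b\cdot Qx_\perp)(-X''\cdot Qx_\perp+\kappa_0x_2)+O(\ep^{1/4}).
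\end{align*}
The integral of $3G\,x_\perp\otimes x_\perp$ over a cross section is $I-e_1\otimes e_1$. Also $|b\cdot Qe_1|\le Ch^{1/2}|b|$. With \eqref{bV}, this gives
\[ \int_D\tau:\E(\phi_1)=\int_{-1}^1\big(X''\cdot V''+\kappa_0\,b\cdot Qe_2\big)\,ds+O(\ep^{1/4}), \]
which proves \eqref{solidres} in the passive case.

In the active case $X$ is planar and $Qe_3=e_3+O(\ep^{1/2})$, so $Qe_2=n_X+O(h^{1/2})$. Furthermore, $\omega=\omega_3e_3$ with $\omega_3=n_X\cdot V'/|X'|^2$, and $b=-\omega_3'n_X$. Hence
\[ b\cdot n_X=-(n_X\cdot V')'+\omega_3\varsigma'. \]
By \eqref{inext}, the last term contributes $O(\ep^{1/4})$.
\end{proof}

\begin{proposition}\label{prop:res}
Let $y$ be the solution of Proposition \ref{prop:3d} with initial value $y^0$. Its centerline $X\in C^1([0,T'];H^2)$ satisfies $\int_0^{T'}\norm{X_t}^2dt\le C$. For all $V\in H^2$ with $V'\cdot X'=0$,
\begin{equation}\label{res}
\big|\ip{\sR^\SB(X)X_t}{V}+\mc B(X,t)[V]\big|\le C\delta^{1/2}\big(1+\norm{\nabla u}_{L^2}\big)\norm{V}_{H^2}.
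\end{equation}
\end{proposition}

\begin{proof}
We have $X_t=J(u\circ y)^\circ$. The first claim thus follows from Propositions \ref{prop:3d} and \ref{prop:fluid}. For the second, let $\norm V_{H^2}=1$. Take $\phi_1$ from Proposition \ref{prop:solid} and its extension $\phi$ from Proposition \ref{prop:fluid}. Equation \eqref{FSIweak} reads
\[ \Lambda\int_{\R^3}\nabla u:\nabla\phi+2(\lambda-1)\Lambda\int_D\E(u):\E(\phi_1)+\int_D\tau:\E(\phi_1)=0. \]
The middle term is at most $C\Lambda\ep^2\norm{\nabla u}_{L^2}$. The other two are given by \eqref{fluidres} and \eqref{solidres}.
\end{proof}

\section{Error estimate}\label{sec:err}
\subsection{Stability of the reduced models}
We need a stability estimate that tolerates residuals in the dual of $H^2$ and a small violation of inextensibility. We prove it with an additional parameter $\nu\in[0,1]$, which will be used to construct solutions. For either model, set
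\[ \mathfrak a_Y(V,\wt V)=\ip{\sR(Y)V}{\wt V}+\nu\ip{V''}{\wt V''},\qquad \norm V_\nu^2=\norm V^2+\nu\norm{V''}^2. \]
We say that $Y\in H^1(0,T;H^2)$ has \emph{residual at most $\mathfrak r(t)$} if
\[ \big|\mathfrak a_Y(Y_t,V)+\mc B(Y,t)[V]\big|\le\mathfrak r(t)\norm V_{H^2}\qquad\text{whenever }V'\cdot Y'=0. \]

\begin{lemma}\label{lem:stab}
Let $X,Y\in H^1(0,T;H^2)$ take values in $\mc K$, and let both have residual at most $\mathfrak r$. Suppose that $|Y'|=1$ and that $\varsigma=|X'|^2-1$ satisfies $\norm\varsigma_{L^\infty}+\norm{\varsigma'}^2\le\varsigma_0\le1$. If $\nu>0$, suppose also that $\varsigma_0=0$. Put $Z=X-Y$ and $k=1+\norm{X_t}_\nu^2+\norm{Y_t}_\nu^2$. Then
\begin{equation}\label{stab}
\frac d{dt}\mathfrak a_Y(Z,Z)+\norm{Z''}^2\le C\big(k+\norm{Y_t}_{H^2}\big)\norm Z_\nu^2+C(\mathfrak r^2+k\varsigma_0),
\end{equation}
with $C$ independent of $\ep$ and $\nu$.
\end{lemma}

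\begin{proof}
The difference $Z$ is almost an allowed test field for both curves. Indeed,
\[ \beta_X:=\frac{Z'\cdot X'}{|X'|^2}=\frac{\varsigma+|Z'|^2}{2|X'|^2},\qquad \beta_Y:=Z'\cdot Y'=\frac{\varsigma-|Z'|^2}2. \]
Let $Z_X=\int_0^s\beta_XX'$ and $Z_Y=\int_0^s\beta_YY'$. Test the equation for $X$ with $Z-Z_X$ and the equation for $Y$ with $Z-Z_Y$, and subtract. The terms with $\kappa_0$ cancel, since $(n_X-n_Y)\cdot Z'=0$. We obtain
\begin{equation}\label{diff}
\begin{aligned}
\mathfrak a_Y(Z_t,Z)+\norm{Z''}^2\le{}&|(\mathfrak a_X-\mathfrak a_Y)(X_t,Z)|+|\mathfrak a_X(X_t,Z_X)|+|\mathfrak a_Y(Y_t,Z_Y)|\\
&+|\ip{X''}{Z_X''}|+|\ip{Y''}{Z_Y''}|+\mathfrak r\big(\norm{Z-Z_X}_{H^2}+\norm{Z-Z_Y}_{H^2}\big).
\end{aligned}
\end{equation}

We have $\norm{Z'}^2\le C\norm Z\norm Z_{H^2}$, and $Z'$ is bounded in $H^1$. Hence
\[ \norm{Z_X}_\nu+\norm{Z_Y}_\nu\le C\big(\norm Z_\nu\norm Z_{H^2}+\varsigma_0\big),\qquad \norm{Z_X}_{H^2}+\norm{Z_Y}_{H^2}\le C\big(\norm Z_{H^2}+\varsigma_0^{1/2}\big). \]
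By Lemma \ref{lem:M}, the first three terms on the right of \eqref{diff} are at most $Ck^{1/2}(\norm Z_\nu\norm Z_{H^2}+\varsigma_0)$. For the next two we use
\[ \ip{X''}{Z_X''}=\int\big(\beta_X|X''|^2+\tfrac12\beta_X'\varsigma'\big),\qquad \ip{Y''}{Z_Y''}=\int\beta_Y|Y''|^2. \]
Both are bounded by $C(\norm{Z'}_{L^\infty}^2+\varsigma_0^{1/2}\norm Z_{H^2}+\varsigma_0)$. Here $\norm{Z'}_{L^\infty}^2\le\eta\norm{Z''}^2+C_\eta\norm Z^2$ for any $\eta>0$. Finally, Lemma \ref{lem:M} gives
\[ \frac d{dt}\mathfrak a_Y(Z,Z)\le2\mathfrak a_Y(Z_t,Z)+C\norm{Y_t}_{H^2}\norm Z^2. \]
Young's inequality now yields \eqref{stab}.
\end{proof}

\begin{proposition}\label{prop:1d}
Fix $T>0$ and $0<c_1<\sep(Y^0)$. For $M=M^\RF$, and for $M=M^\SB$ with $\ep$ small, \eqref{model} has a unique solution with $Y(0)=Y^0$ on an interval $[0,T_1]$, where $0<T_1\le T$. It satisfies $\sep(Y)\ge c_1$ and $\norm Y_{H^1(0,T_1;H^2)}\le C$. Either $T_1=T$ or $\sep(Y(T_1))=c_1$.
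\end{proposition}

\begin{proof}
Let $\nu>0$. The space $\{V\in H^2:V'\cdot Y'=0\}$ is the range of the projection
\[ \Pi_YV=V-\int_0^s(V'\cdot Y')\,Y'/|Y'|^2, \]
which depends smoothly on $Y\in H^2$. The form $\mathfrak a_Y$ is coercive on $H^2$ and Lipschitz in $Y$. Requiring $Y_t$ to lie in this space, with zero residual, therefore defines an ordinary differential equation in $H^2$ with a locally Lipschitz vector field. Its solution $Y=Y^\nu$ keeps $|Y'|=1$.

Test with $Y_t$. In the active case $(n_Y\cdot Y_t')'=\p_t(n_Y\cdot Y'')$, so in both cases
\[ \frac d{dt}\int\Big(\frac12|Y''|^2-\kappa_0\,n_Y\cdot Y''\Big)+\mathfrak a_Y(Y_t,Y_t)=-\int\p_t\kappa_0\,n_Y\cdot Y''. \]
Thus $\norm{Y''}$ and $\int\mathfrak a_Y(Y_t,Y_t)\,dt$ are bounded in terms of $T$, $Y^0$ and $\kappa_0$ alone. We choose $\mc K$ with $C_2$ larger than the resulting bound and with $c_2<c_1$. The solution then exists up to a time $T^\nu$, at which $T^\nu=T$ or $\sep(Y)=c_1$.

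Let $\mathfrak e(t)=\mathfrak a_Y(Y_t,Y_t)$. The compatibility of $Y^0$ allows two integrations by parts:
\[ \mathfrak e(0)=-\ip{((Y^0)''-\kappa_0n_{Y^0})''}{Y_t(0)}\le C\mathfrak e(0)^{1/2}. \]
Hence $\mathfrak e(0)\le C$. Apply Lemma \ref{lem:stab} to $Y$ and $X=Y(\cdot+\theta)$. The shift in $\kappa_0$ gives $\mathfrak r\le C\theta$. Integrate in time, divide by $\theta^2$ and let $\theta\to0$. This gives
\[ \mathfrak e(t)+\int_0^t\norm{Y_t''}^2\le C+C\int_0^t\big(1+\mathfrak e+\norm{Y_t''}\big)\mathfrak e. \]
Absorb $\norm{Y_t''}$ by Young's inequality. Since $\int\mathfrak e\,dt\le C$, Gronwall's inequality bounds $Y^\nu$ in $H^1(0,T^\nu;H^2)$, uniformly in $\nu$ and $\ep$. In particular, the $Y^\nu$ are equicontinuous in time with values in $H^2$.

Along a sequence $\nu\to0$ we have $T^\nu\to T_1>0$. For the problem with $\nu=0$, the curve $Y^\nu$ has residual at most $\nu\norm{(Y^\nu_t)''}$. By Lemma \ref{lem:stab}, the sequence is Cauchy in $L^\infty L^2\cap L^2H^2$ on compact subintervals of $[0,T_1)$. We may therefore pass to the limit with the test fields $\Pi_{Y^\nu}V$, and we obtain \eqref{modelweak}. By interpolation the convergence is also uniform in $C^1$. With the equicontinuity, this gives the statements about $\sep$. Uniqueness follows from Lemma \ref{lem:stab}.
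\end{proof}

\subsection{Proof of Theorems \ref{thm:wp} and \ref{thm:err}}
\emph{The reduced models.} For $M^\RF$, Proposition \ref{prop:1d} applies with arbitrary $T$ and $c_1$. This gives $Y^\RF$ and the characterization of $T_{\max}$. Fix $T<T_{\max}$ and let
\[ c_\Gamma=\min_{t\le T}\sep(Y^\RF(t))\in(0,1]. \]
Apply the proposition to $M^\SB$ with $c_1=c_\Gamma/2$. By part 3 of Lemma \ref{lem:M}, $Y^\SB$ has residual at most $C\Lambda^{-1}\norm{Y^\SB_t}$ in the resistive force model. Lemma \ref{lem:stab} and Gronwall's inequality give, on $[0,T_1]$,
\begin{equation}\label{SBRF}
\norm{Y^\SB-Y^\RF}_{L^\infty L^2\cap L^2H^2}\le C/\Lambda.
\end{equation}
Both curves are bounded in $H^2$, so they are uniformly close in $C^1$. Hence $\sep(Y^\SB)>c_\Gamma/2$ for small $\ep$, and $T_1=T$.

\emph{A criterion for separation.} Let $y$ be $C_1$-admissible. By \eqref{FQ} and convexity, there is $d_0=d_0(C_1)>0$ such that
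\[ |y(x)-y(\wt x)|\ge\tfrac12|x-\wt x|\qquad\text{whenever }|s-\wt s|\le d_0. \]
Suppose in addition that $|y(x)-Y^\RF(s,t)|$ is sufficiently small on $\Sigma_\ep^0$, in terms of $c_\Gamma d_0$, for some $t\le T$. For small $\ep$, the remaining pairs of points then satisfy $|y(x)-y(\wt x)|\ge\frac12c_\Gamma|x-\wt x|$. Thus
\begin{equation}\label{sepcrit}
\sep(y)\ge c_\Gamma/2.
\end{equation}
By \eqref{data}, this applies to $y^0$.

\emph{The three-dimensional solution.} Apply Proposition \ref{prop:3d} with $c_0=c_\Gamma/4$, and let $X$ be the centerline of the solution on $[0,T']$. We use Lemma \ref{lem:stab} for the slender body model, with $\nu=0$ and $Y=Y^\SB$. By \eqref{data}, \eqref{close}, \eqref{inext} and Propositions \ref{prop:res} and \ref{prop:1d},
\[ \norm{Z(0)}^2+\varsigma_0\le C\ep^{1/2},\qquad \int_0^{T'}\mathfrak r^2\,dt\le C\delta,\qquad \int_0^{T'}\big(k+\norm{Y_t}_{H^2}\big)\,dt\le C. \]
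Since $\ep^{1/2}\le\delta$, Gronwall's inequality gives
\begin{equation}\label{main}
\sup_{t\le T'}\norm{X-Y^\SB}^2+\int_0^{T'}\norm{X-Y^\SB}_{H^2}^2\,dt\le C\delta=C\ep^\gamma.
\end{equation}
By \eqref{close}, \eqref{SBRF}, \eqref{main} and interpolation, $y-Y^\RF$ tends to zero uniformly on $\Sigma^0_\ep\times[0,T']$ as $\ep\to0$. So \eqref{sepcrit} holds on $[0,T']$ for small $\ep$. The alternative $\sep(y(T'))=c_\Gamma/4$ is impossible, and $T'=T$.

This proves Theorem \ref{thm:wp}. The estimates \eqref{errSB} and \eqref{errRF}, and their $L^2H^2$ versions, follow from \eqref{close}, \eqref{SBRF} and \eqref{main}.

\emph{The flow.} Let $w=\frac1{8\pi}\sS*\zeta$, which is smooth and belongs to $\mc V$ at each time. By \eqref{close}, the pair $V=w\circ X$, $\phi_1=w|_D$ satisfies \eqref{phi1}. Let $\phi$ be the extension from Proposition \ref{prop:fluid}. Since $w-\phi$ vanishes in $D$, \eqref{FSIweak} gives $\int\nabla u:\nabla(w-\phi)=0$. Write $Y=Y^\SB$ and $\sR=\sR^\SB$. Then
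\begin{align*}
\Lambda\int u\cdot\zeta&=\Lambda\int\nabla u:\nabla\phi=\ip{\sR(X)(w\circ X)}{X_t}+O\big(\delta^{1/2}\norm{\nabla u}_{L^2}\big),\\
\Lambda\int u^\SB\cdot\zeta&=\ip{\sR(Y)(w\circ Y)}{Y_t}.
\end{align*}
By Lemma \ref{lem:M}, the two inner products differ by
\[ \ip{\sR(Y)(w\circ Y)}{Z_t}+O\big(\norm Z_{H^2}\norm{X_t}\big). \]
The function $\sR(Y)(w\circ Y)$ is bounded in $H^1(0,T;L^2)$. Integrate over $[0,T]$, by parts in the first term, and use \eqref{main}. This proves \eqref{errflow}. \qed

\appendix
\section{Appendix}\label{app}
We prove the lemmas of Section \ref{sec:key}. All lengths are measured in units of $\ep$.

\subsection{Rigidity}
We use the theorem of Friesecke, James and M\"uller \cite{FJM}. On a bounded Lipschitz domain, every $y\in H^1$ admits a rotation $Q$ with
\[ \norm{\nabla y-Q}_{L^2}\le C\norm{{\rm dist}(\nabla y,SO(3))}_{L^2}. \]
The constant is invariant under dilations and uniform over uniformly bi-Lipschitz images of a fixed domain. In particular, it is uniform over convex sets with a bounded ratio of diameter to inradius.

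\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Since $\det F>0$, we have ${\rm dist}(F,SO(3))\le|\Xi|$. The theorem on $\Sigma_*$ and Poincar\'e's inequality give the $H^1$ bound.

Let $x\in\Sigma_*$ and $0<r\le1$. Set $\Omega=\Sigma_*\cap B_r(x)$ and $S=(I+\Xi(x))^{1/2}$. On $\Omega$ we have ${\rm dist}(FS^{-1},SO(3))\le CNr^\alpha$. Apply the theorem to $y\circ S^{-1}$ on the convex set $S\Omega$. It shows that the root mean square oscillation of $F$ on $\Omega$ is at most $CNr^\alpha$. Campanato's criterion gives $[F]_{C^\alpha(\Sigma_*)}\le CN$. Together with the $H^1$ bound, this proves the $C^{1,\alpha}$ bound.
\end{proof}

\subsection{Localization}
We use the Main Lemma of Mateu, Orobitg and Verdera \cite{MOV}; the underlying cancellation is familiar from vortex patches \cite{BC}. Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, and let $\mc C$ be a Calder\'on--Zygmund operator with a smooth, even, homogeneous kernel. Then $\sigma\mapsto\mc C(1_\Omega\sigma)$ is bounded from $C^\alpha(\overline\Omega)$ to $C^\alpha(\overline\Omega)$ and to $C^\alpha(\R^3\setminus\Omega)$.

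\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $\mc X$ be the space of $L^2(\R^3)$ functions that are $C^\alpha$ on each side of $\p\Omega$. Every such function is the sum of an element of $L^2\cap C^\alpha(\R^3)$ and a function $1_\Omega\sigma$ with $\sigma\in C^\alpha(\overline\Omega)$. Hence every Fourier multiplier that is even, homogeneous of degree zero and smooth away from the origin is bounded on $\mc X$. This applies to the solution operator $(f,g)\mapsto(\nabla v,p)$ of
\[ -\Delta v+\nabla p=\dive f,\qquad \dive v=g\qquad\text{in }\R^3. \]
The choice $f=-2\cdot1_\Omega\sigma$, $g=0$ gives $\E(v)=\mc P(1_\Omega\sigma)$. Since $v$ is also controlled in $L^6$, this proves the boundedness statement.

Let $d\in C^{1,\alpha}(\overline\Omega)$ be small. Extend it to a compactly supported field by a bounded linear operator, and put $\Phi={\rm id}+d$ and $A=(\nabla\Phi)^{-1}$. Pulled back by $\Phi$, the problem for the domain $\Phi(\Omega)$ is
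\[ \dive\big(\det(\nabla\Phi)\,(\nabla v\,A-pI-2\cdot1_\Omega\sigma)A^{\rm T}\big)=0,\qquad \tr(\nabla v\,A)=0. \]
Its coefficients are analytic functions of $d$ with values in $C^\alpha(\R^3)$, and at $d=0$ it is the system above. A Neumann series in $\mc X$ shows that its solution operator is analytic in $d$. Taking $\Omega=D$ and $d=(\wt y-y)\circ y^{-1}$, for $\wt y$ near $y$, proves smooth dependence on the embedding.

Now take $\Omega=\Sigma_*$, with $d$ from Lemma \ref{lem:rigid} and $N_0$ small. Since $\chi\sigma$ is supported in the cell, the same argument gives
\[ \norm{\mc G_y(\chi\sigma)-\mc G_*(\chi\sigma)}_{C^\alpha(\Sigma_*)}\le CN\norm\sigma_\alpha. \]

It remains to estimate $\chi\mc G_y\sigma-\mc G_y(\chi\sigma)$. Because $\sep(y)\ge c_0$, the function $\chi\circ y^{-1}$ has an extension $\wt\chi$ to $\R^3$ that is bounded and Lipschitz, uniformly in $\ep$. In the variable $\xi=y(x)$, the commutator has kernel
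\[ \mathfrak k(\xi-\xi')\big(\wt\chi(\xi)-\wt\chi(\xi')\big), \]
where $\mathfrak k$ is smooth and homogeneous of degree $-3$. This kernel is at most $C\min(|\xi-\xi'|^{-2},|\xi-\xi'|^{-3})$, and its gradient in $\xi$ is at most $C|\xi-\xi'|^{-3}$. The commutator is therefore bounded by $C(\norm\sigma_\infty+\norm\sigma_2)$.

To bound its increment over a distance $r<1/2$, split the integral at $|\xi-\xi'|=2r$ and at $|\xi-\xi'|=1$. This gives $Cr|\log r|(\norm\sigma_\infty+\norm\sigma_2)$. Since $y$ is uniformly Lipschitz, \eqref{localize} follows. Taking symmetric parts gives the bound for $P_y$.
\end{proof}

\subsection{The quadratic identity}
We use the classical properties of the Stokes double layer potential $\mc Dd$ on a smooth closed surface, for a density $d\in C^{1,\alpha}$ \cite{HW}. It solves the Stokes equations off the surface, decays at infinity, and has continuous traction across the surface. Its $C^{1,\alpha}$ norm on the interior is at most $C\norm d_{C^{1,\alpha}}$. With a suitable choice of sign, its interior and exterior traces are $(-\frac12+K)d$ and $(\frac12+K)d$. Here $K$ is a pseudodifferential operator of order $-1$, so it maps $C^\alpha$ to $C^{1,\alpha}$.

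\begin{proof}[Proof of Lemma \ref{lem:quad}]
The field $v=1_{\Sigma_*}d+\mc Dd$ has no jump across $\p\Sigma_*$, so it belongs to $\mc V$. Continuity of the traction of $\mc Dd$ shows that $\E(v)-1_{\Sigma_*}\E(d)$ is orthogonal to $\E(\mc V)$. Thus
\[ (P_*-1)\E(d)=\E(\mc Dd)\qquad\text{in }\Sigma_*. \]
Apply this identity once more, to the divergence-free field $\mc Dd$, whose interior trace is $(-\frac12+K)d$:
\[ (2P_*-1)\E(\mc Dd)=\E\big(\mc Dd+2\mc D(-\tfrac12+K)d\big)=2\E(\mc DKd). \]
This proves \eqref{quad}.

For $\sigma\in C^\alpha$ we have $P_*\sigma=\E(v)$, where $v$ is divergence-free and $\norm v_{C^{1,\alpha}(\Sigma_*)}\le C\norm\sigma_{C^\alpha}$. By \eqref{quad}, the operator $P_*(P_*-1)(2P_*-1)$ is therefore compact. For $\lambda>0$, the polynomial $1+(\lambda-1)x$ does not vanish at $0$, $\frac12$ or $1$. It is thus coprime to $x(x-1)(2x-1)$, and $A_*$ is invertible modulo compact operators. Its index is zero, by continuity in $\lambda$. It is injective because $A_*\ge\min(1,\lambda)$ on $L^2$.
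\end{proof}

\subsection{Extension operator}
\begin{proof}[Proof of Lemma \ref{lem:ext}]
After rescaling, we must prove $\norm{\nabla\wt w}_{L^2}\le C\norm w_{H^1(D)}$. Divide the range of $s$ by points $s_0<\dots<s_n$ with gaps between $2$ and $3$, and let
\[ \Omega_j=y\big(\Sigma\cap\{s_{j-1}<s<s_{j+1}\}\big). \]
By Lemma \ref{lem:rigid}, the sets $\Omega_j$ and $\Omega_j\cap\Omega_{j+1}$ are images of convex sets of unit size under maps that are $O(\ep^{1/2})$-close to rigid motions in $C^1$. They are therefore star-shaped with respect to balls of a fixed radius. On such sets the regularized Poincar\'e operator \cite{CMc} provides vector potentials $\psi_j$ with
\[ \curl\psi_j=w,\qquad \norm{\psi_j}_{H^2(\Omega_j)}\le C\norm w_{H^1(\Omega_j)}. \]

On $\Omega_j\cap\Omega_{j+1}$ we have $\psi_{j+1}-\psi_j=\nabla g_j$, with $\norm{g_j}_{H^3}\le C\norm w_{H^1(\Omega_j\cup\Omega_{j+1})}$. Let $\chi_j$ be a smooth function of the affine coordinate along the local axis, equal to $0$ near the face $s=s_j$ and to $1$ near the face $s=s_{j+1}$. Define $\psi=\psi_j+\nabla(\chi_jg_j)$ on each overlap, and $\psi=\psi_1$ or $\psi=\psi_{n-1}$ on the two end pieces. These definitions match across the faces. Hence
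\[ \curl\psi=w\ \text{ in }D,\qquad \norm\psi_{H^2(D)}\le C\norm w_{H^1(D)}. \]

Since $\sep(y)\ge c_0$, a unit ball meets only a part of the fiber of bounded length. On that part $y$ is $C^1$-close to a rigid motion. So $D$ is a Lipschitz domain whose local constants are independent of $\ep$. Stein's theorem \cite[Ch.~VI]{stein} extends $\psi$ to $H^2(\R^3)$, with a bound that depends only on these constants. We take $\wt w$ to be the curl of this extension.
\end{proof}

\end{document}
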